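\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath}
\usepackage{latexsym}

\newcommand{\co}{{\mathbb C}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cT}{{\cal T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\bigskip\begin{center}\textbf{#1}\end{center}\medskip}
\newcommand{\subhead}[1]{\smallskip\begin{center}{\tt #1}\end{center}\smallskip}
\newcommand{\eop}{{\hfill $\Box$}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{defi}{Definition}

\title{Quantum channels and processes with constant bond dimension have polynomial-size circuits}
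\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every quantum channel on $N$ qudits of dimension $d$ whose Choi operator is a matrix product operator of bond dimension $D$ is implemented, within diamond distance $\eps$, by a circuit of $N^{O(\log 2D)}\poly(d,1/\eps)$ gates. No local purification, translation invariance, or bound on a condition number is assumed. The same bound holds for simulating an $N$-round process tensor round by round against an arbitrary adaptive user. We also obtain polynomial circuits for tree tensor network channels and circuits of size $2^{O(\sqrt N)}$ for channels on a square grid. The proof normalizes the positive cones attached to the blocks of a binary tree and evaluates the resulting operator formula by one well-conditioned linear system. The circuits are non-uniform.

\medskip

\begin{flushright}
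\noindent \textbf{AMS 2020} {\em subject classification:} 81P68, 81P47, 68Q12, 15A69
\end{flushright}
\end{abstract}

\head{1. Introduction}

We consider quantum channels on $N\ge 2$ sites. The site $t$ has an input space $A_t$ and an output space $B_t$, both equal to $\co^d$. For a set of sites $u$, we write $A_u,B_u$ for the corresponding tensor products and put $H_u=A_u\otimes B_u$. The subscript is dropped when $u$ contains all sites. A channel $\Phi$ is described by its {\em Choi operator} $J$ on $H$, for which we use the convention
$$
\bra{a',b'}\,J\,\ket{a,b}\ =\ \bra{b}\,\Phi\bigl(\ket a\bra{a'}\bigr)\,\ket{b'}\,.
$$
Thus $J\ge0$ and $\tr_BJ=I$.

\begin{defi}\label{d.mpo}
An operator $J$ on $H$ is a matrix product operator of bond dimension $D$ if
$$
J\ =\ \sum_{i_1,\ldots,i_N=1}^D W^{(1)}_{i_1i_2}\otimes W^{(2)}_{i_2i_3}\otimes\cdots\otimes W^{(N)}_{i_Ni_1}
$$
for some operators $W^{(t)}_{ij}$ on $H_t$. A channel has bond dimension $D$ if its Choi operator does.
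\end{defi}

\begin{defi}\label{d.circ}
A circuit is a sequence of arbitrary one- and two-qubit gates; its size is the number of gates. It implements $\Phi$ with error $\eps$ if, with its ancillas prepared in the state $\ket 0$ and all qubits outside $B$ discarded, it defines a channel within $\eps$ of $\Phi$ in the diamond norm.
\end{defi}

A channel of constant bond dimension is specified by $O(Nd^4)$ numbers. Does it also have a small circuit? The difficulty is that the tensors $W^{(t)}$ need not describe physical operations. Positivity and preservation of the trace are properties of the whole sum and may result from cancellations. The known results are as follows.

\medskip

\noindent\textbf{1.} Every pure matrix product state is prepared by $N\poly(d,D)$ gates~\cite{SSVCW}.

\medskip

\noindent\textbf{2.} Matrix product unitaries generated by one tensor with periodic boundary are cellular automata~\cite{CPSV}. For general matrix product unitaries, Styliaris, Trivedi and Cirac~\cite{STC} construct circuits of depth $O(N^\beta\poly D)$ with $\beta\le 1+\log(\sqrt D/s_{\min})$, where $s_{\min}$ is the smallest nonzero Schmidt value of the normalized Choi state. This estimate of the exponent is not bounded in terms of $D$.

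\medskip

\noindent\textbf{3.} Stucchi, Cirac, Trivedi and Styliaris~\cite{SCTS} study matrix product channels that are translation invariant and have a {\em local purification}, i.e., a Stinespring isometry of matrix product form. They obtain circuits of constant depth. Local purification is a real restriction: already for states, the bond dimension of a purification is not bounded by any function of $D$~\cite{DSPC}.

\medskip

\noindent\textbf{4.} Any matrix product operator can be embedded in a unitary circuit tensor by tensor~\cite{NM}. The normalization is then a product of $N$ local factors and may be exponentially large.

\medskip

\noindent\textbf{5.} If the sites are moments of time, then $J$ is a process tensor, or a quantum comb~\cite{CDP,GW,PRFPM}. A small quantum memory gives a small bond dimension. The converse fails: there are stationary processes with a three-dimensional linear model and with no quantum realization of finite dimension~\cite{FLW}.

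\bigskip

These results leave open whether a bounded bond dimension alone guarantees a polynomial circuit. In this paper we show that it does. Every channel of bond dimension $D$ is implemented with error $\eps$ by
\begin{equation}\label{size}
N^{O(\log 2D)}\,\poly(d,1/\eps)
\end{equation}
gates (Theorem~\ref{th.chain}). This follows from a bound in terms of the Schmidt ranks of $J$ along an arbitrary binary tree (Theorem~\ref{th.tree}). The same size~(\ref{size}) suffices to simulate a process tensor causally, when each output has to be released before the next input is chosen (Theorem~\ref{th.proc}). The theorems assert that the circuits exist. We do not claim that they can be found from the tensors in polynomial time.

As in~\cite{STC}, we merge blocks of sites along a tree. A block, however, does not carry a channel of its own. It carries a low-dimensional cone of positive operators, the slices of $J$. In Section~3 we choose a central element of each cone and change coordinates so that the normalized slices become bounded by constants that depend only on dimensions. This change of coordinates need not be accurate, so it can be given by a polynomial of bounded degree. Consequently, all normalized slices are given {\em exactly} by formulas of logarithmic depth with bounded subformulas (Section~4). Such formulas have small circuits (Section~2). Channels are treated in Section~5, process tensors in Section~6, and other tensor networks and measurements in Section~7. Three technical proofs are placed in the Appendix.

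\smallskip

Throughout the paper, $\|\cdot\|$ is the operator norm, a {\em contraction} is an operator of norm at most one, $|C|=(C^\dagger C)^{1/2}$, and logarithms are binary. We write $\poly(x,y,\ldots)$ for a quantity bounded by $(2xy\cdots)^c$ with an absolute constant $c$, and we assume $\eps,\delta\in(0,1)$. We take $d\ge2$ to be a power of two. Other input and output dimensions are reduced to this case by composing with single-site channels, which does not increase $D$.

\head{2. Formulas with bounded subformulas}

In this section the qubits are divided into {\em registers} of dimension at most $d^3$. A contraction that acts on one register is called {\em elementary}; the identity is elementary.

\begin{defi}\label{d.compl}
An elementary operator has complexity at most $1$. A contraction $Z$ has complexity at most $ws$ if
\begin{equation}\label{step}
Z\ =\ \sum_i c_i\,Z_{i1}\cdots Z_{ib_i}\,,\qquad b_i\ge 1\,,\qquad |c_i|\le w\,,\qquad \sum_i(b_i+1)\le w\,,
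\end{equation}
where all $Z_{ik}$ are contractions of complexity at most $s$.
\end{defi}

The essential requirement is that the sum~(\ref{step}) is again a contraction, although its coefficients may be large.

We denote by $\iota$ the isometry that adds ancillas in the state $\ket0$. A circuit $U$ {\em encodes} an operator $Z$ if $\iota^\dagger U\iota=Z$. An elementary operator is encoded by $\poly(d)$ gates, through its unitary dilation. If $Z_1,\ldots,Z_n$ are encoded by circuits of size $g$, then $\sum c_iZ_i/\sum|c_i|$ is encoded by a circuit of size $\poly(n,g)$~\cite{CW}. We also use the singular value transformation.

\medskip

\noindent\textbf{Theorem A}~\cite[Corollary 18 and Lemma 19]{GSLW}. {\em Suppose that a circuit of size $g$ encodes an operator with the singular value decomposition $\sum s_i\ket{\psi_i}\bra{\phi_i}$. Let $p$ be an odd real polynomial of degree $n$ with $|p|\le1$ on $[-1,1]$. Then $\sum p(s_i)\ket{\psi_i}\bra{\phi_i}$ is encoded by a circuit of size $\poly(n,g)$.}

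\begin{prop}\label{p.enc}
If $Z$ has complexity at most $s$, then for every $\delta$ there are an operator $\tilde Z$ with $\|\tilde Z-Z\|\le\delta$, a number $1\le\alpha\le\poly(s,1/\delta)$, and a circuit of size $\poly(d,s,1/\delta)$ that encodes $\tilde Z/\alpha$.
\end{prop}

The proof is in the Appendix. It writes the formula as a sum over paths, as in~\cite{V}, and the sum over paths as the solution of one linear system, as is done for differential equations in~\cite{BCOW}. Encoding the subformulas one after another would cost a logarithmic factor for error reduction at each level, which is too much at depth $\log N$. Transducers~\cite{BJY} are another known way to avoid such factors.

The following polynomials are used several times:
$$
f_q(y)\ =\ \sum_{j=0}^{q-1}a_j(1-y)^j\,,\qquad a_j=4^{-j}\binom{2j}{j}\,.
$$
They are the partial sums of the binomial series for $y^{-1/2}$. Since $1=a_0\ge a_1\ge\cdots>0$, the tail of the series is at most $(1-y)^qy^{-1/2}$. Therefore
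\begin{equation}\label{fq}
1-(1-y)^q\ \le\ \sqrt y\,f_q(y)\ \le\ 1\qquad\mbox{and}\qquad y(1-y)^q\le 1/q\,,\qquad y\in[0,1]\,,
\end{equation}
where the last inequality follows from $1-y\le e^{-y}$.

\begin{lemma}\label{l.fun}
Let $0\le Z\le I$ have complexity at most $s$. Then

{\rm a)} every contraction of the form $\sum_{j<q}c_j(I-Z)^j$ or $\sum_{j<q}c_jZ(I-Z)^j$ with $|c_j|\le1$ has complexity at most $8q^2s$;

{\rm b)} $Z^{1/2}$ is within $\delta$ of a contraction of complexity $\poly(s,1/\delta)$.
\end{lemma}
{\tt Proof.} The contraction $I-Z$ has complexity at most $4s$, and both sums have the form~(\ref{step}) with $w=2q^2$. This gives a). By~(\ref{fq}) we have $0\le\sqrt y-yf_q(y)\le\sqrt y\,(1-y)^q\le q^{-1/2}$. So in b) one can take $Zf_q(Z)$ with $q=\lceil\delta^{-2}\rceil$.
\eop

The next proposition implements the isometric factor in the polar decomposition of an operator.

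\begin{prop}\label{p.polar}
Let $M\ge1$ and $\|C-MZ\|\le\delta$, where $Z$ has complexity at most $s$. Then there is a circuit $U$ of size $\poly(d,s,M,1/\delta)$ such that
$$
\bigl\|\,U\iota\,|C|-\iota\,C\,\bigr\|\ \le\ 6\sqrt{M\delta}\,.
$$
Apart from its ancillas, $U$ acts only on the registers involved in $C$ and in the formula for $Z$.
\end{prop}
The proof is in the Appendix.

\head{3. Normalization along a tree}

By a {\em tree} we mean a rooted binary tree whose nodes are sets of sites. The root is the set of all sites, the leaves are single sites, and each internal node $u$ is the disjoint union of its two children $u'$ and $u''$.

We fix a tree and a nonzero operator $J\ge0$ on $H$. A {\em slice} of $J$ on a set $u$ is an operator $\tr_{\bar u}[J(I\otimes S)]$, where $S\ge0$ acts on the complement $\bar u$. Slices are positive semidefinite. Let $E_u$ be their real linear span and let $r_u=\dim E_u$. This is the operator Schmidt rank of $J$ between $u$ and $\bar u$, i.e., the least number of terms in a decomposition $J=\sum x_i\otimes y_i$ across that cut. A slice of a slice is a slice of $J$. Hence, for disjoint sets $u_1,\ldots,u_k$,
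\begin{equation}\label{nest}
E_{u_1\cup\cdots\cup u_k}\ \subset\ E_{u_1}\otimes\cdots\otimes E_{u_k}\,.
\end{equation}

Channels and process tensors require different ways of measuring the size of a slice. We treat them together.

\begin{defi}\label{d.test}
A system of testers assigns to each node $u$ a compact set $\cT_u$ of positive semidefinite operators on $H_u$ such that, with the notation $\nu_u(x)=\max_{T\in\cT_u}\tr(Tx)$ for $x\ge0$,

{\rm (T1)} $d^{-|u|}I\in\cT_u$, and $\tr T=d^{|u|}$ for all $T\in\cT_u$;

{\rm (T2)} $T'\otimes T''\in\cT_u$ for all $T'\in\cT_{u'}$, $T''\in\cT_{u''}$;

{\rm (T3)} $\nu_u(x'\otimes x'')\le\nu_{u'}(x')\,\nu_{u''}(x'')$ for all $x',x''\ge0$.
\end{defi}

The function $\nu_u$ is monotone, homogeneous and subadditive. The {\em parallel testers} are the operators $\rho\otimes I_{B_u}$, where $\rho$ is a density operator on $A_u$. For them, $\nu_u(x)=\|\tr_{B_u}x\|$, and (T1)--(T3) are immediate.

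We begin with a maximal volume argument, the same as in Auerbach's lemma and in the construction of barycentric spanners~\cite{AK}.

\begin{lemma}\label{l.centre}
For each node $u$ there is $\sigma_u\in E_u$ such that $\sigma_u\ge0$, $\nu_u(\sigma_u)\le1$, and $x\le r_u\,\nu_u(x)\,\sigma_u$ for all positive semidefinite $x\in E_u$.
\end{lemma}
{\tt Proof.} The set $\cB=\{x\in E_u\ |\ x\ge0,\ \nu_u(x)\le1\}$ is convex and spans $E_u$. By (T1) it is compact. Choose $x_1,\ldots,x_{r_u}\in\cB$ with the largest absolute value of the determinant. By Cramer's rule, each $x\in\cB$ equals $\sum c_ix_i$ with $|c_i|\le1$. Since $x_i\ge0$, we get $x\le\sum x_i$. It remains to put $\sigma_u=r_u^{-1}\sum x_i$.
\eop

Let $F_t$ be a copy of $H_t$, and let $F_u=\bigotimes_{t\in u}F_t$. To an invertible operator $R_u:H_u\to F_u$ we associate the change of coordinates
$$
\cK_u(x)\ =\ (R_u^{-1})^\dagger\,x\,R_u^{-1}\,,\qquad\mbox{so that}\qquad x\ =\ R_u^\dagger\,\cK_u(x)\,R_u\,.
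$$
Put $\kappa_u=9r_u$ for an internal node and $\kappa_u=d^2$ for a leaf.

\begin{defi}\label{d.norm}
An invertible operator $R_u$ normalizes the node $u$ if $\nu_u(R_u^\dagger R_u)\le1$ and $\cK_u(x)\le\kappa_u\nu_u(x)I$ for all positive semidefinite $x\in E_u$.
\end{defi}

For a normalized node, we fix an Auerbach basis $Z_{u,1},\ldots,Z_{u,r_u}$ of the space $\cK_u(E_u)$ with the operator norm. This means that the basis elements and the coordinate functionals all have norm one~\cite{Woj}. The following lemma shows that a positive operator on several normalized blocks is bounded in the product coordinates, with no loss depending on the dimensions of the spaces $H_u$.

\begin{lemma}\label{l.prod}
Let $u_1,\ldots,u_k$ be disjoint normalized nodes, $x\in E_{u_1}\otimes\cdots\otimes E_{u_k}$, and
$$
X\ =\ (\cK_{u_1}\otimes\cdots\otimes\cK_{u_k})(x)\ =\ \sum c_{j_1\ldots j_k}\,Z_{u_1,j_1}\otimes\cdots\otimes Z_{u_k,j_k}\,.
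$$
Then $|c_{j_1\ldots j_k}|\le\|X\|$. If, in addition, $x\ge0$ and $\tr[x(T_1\otimes\cdots\otimes T_k)]\le1$ for all $T_i\in\cT_{u_i}$, then
$$
|c_{j_1\ldots j_k}|\ \le\ \prod_i\kappa_{u_i}\,,\qquad \|X\|\ \le\ \prod_i r_{u_i}\kappa_{u_i}\,.
$$
\end{lemma}
{\tt Proof.} By the Hahn--Banach theorem, each coordinate functional extends with norm one to all Hermitian operators on $F_{u_i}$. So it is a real combination of functionals $\bra\phi\cdot\ket\phi$ with unit vectors $\phi$, and the absolute values of the coefficients sum to one. Hence $|c_{j_1\ldots j_k}|$ is at most the maximum of $|\bra\phi X\ket\phi|$ over unit product vectors $\phi=\phi_1\otimes\cdots\otimes\phi_k$. This proves the first claim.

For the second one, put $S_i=R_{u_i}^{-1}\ket{\phi_i}\bra{\phi_i}(R_{u_i}^{-1})^\dagger\ge0$. Then $\bra\phi X\ket\phi=\tr[x(S_1\otimes\cdots\otimes S_k)]$. By Definition~\ref{d.norm},
\begin{equation}\label{swap}
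\tr(zS_i)\ \le\ \kappa_{u_i}\max_{T\in\cT_{u_i}}\tr(zT)\qquad\mbox{for all}\quad z\in E_{u_i},\ z\ge0\,.
\end{equation}
Contracting $x$ with positive semidefinite operators on all blocks but the $i$th gives such an operator $z$. So~(\ref{swap}) replaces $S_1,\ldots,S_k$ by testers one at a time, at the cost of the factors $\kappa_{u_i}$. Thus $0\le\bra\phi X\ket\phi\le\prod\kappa_{u_i}$. The bound for $\|X\|$ follows by the triangle inequality.
\eop

We now define the operators $R_u$ from the leaves to the root. For a leaf, $R_t=d^{-1/2}I$, where $I$ identifies $H_t$ with $F_t$. For an internal node, we put
\begin{equation}\label{G}
g_u\ =\ 1+r_{u'}\kappa_{u'}\,r_{u''}\kappa_{u''}\,,\qquad G_u\ =\ I+(\cK_{u'}\otimes\cK_{u''})(\sigma_u)\,,
\end{equation}
\begin{equation}\label{R}
P_u\ =\ g_u^{-1/2}f_{g_u}(G_u/g_u)\,,\qquad Y_u\ =\ (3P_u)^{-1}\,,\qquad R_u\ =\ Y_u\,(R_{u'}\otimes R_{u''})\,.
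\end{equation}

\begin{prop}\label{p.norm}
The operators $R_u$ are well defined and normalize all nodes. For each internal node,
\begin{equation}\label{P}
I\ \le\ G_u\ \le\ g_uI\,,\qquad \tfrac12\,g_u^{-1/2}I\ \le\ P_u\ \le\ I\,.
\end{equation}
\end{prop}
{\tt Proof.} For a leaf, (T1) gives $\nu_t(I/d)=1$ and $\tr x\le d\,\nu_t(x)$. Hence $\cK_t(x)=dx\le d^2\nu_t(x)I$ for $x\ge0$.

Suppose that the children of $u$ are normalized. By~(\ref{nest}) and (T2), Lemma~\ref{l.prod} applies to $x=\sigma_u$ and gives $I\le G_u\le g_uI$. Since $(1-1/g_u)^{g_u}<1/2$, inequality~(\ref{fq}) yields
$$
\tfrac12\,G_u^{-1/2}\ \le\ P_u\ \le\ G_u^{-1/2}\,.
$$
This proves~(\ref{P}). The operators $P_u$ and $G_u$ commute, so $\frac19G_u\le Y_u^2\le\frac49G_u$. Write $S_u=R_u^\dagger R_u$ and conjugate the last inequalities by $R_{u'}\otimes R_{u''}$:
$$
\tfrac19\,\bigl(S_{u'}\otimes S_{u''}+\sigma_u\bigr)\ \le\ S_u\ \le\ \tfrac49\,\bigl(S_{u'}\otimes S_{u''}+\sigma_u\bigr)\,.
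$$
The upper bound and (T3) give $\nu_u(S_u)\le8/9$. The lower bound and Lemma~\ref{l.centre} give $x\le9r_u\nu_u(x)S_u$ for positive semidefinite $x\in E_u$. This is the inequality $\cK_u(x)\le\kappa_u\nu_u(x)I$.
\eop

\begin{remark}
{\em The constant $\kappa_u$ does not depend on the constants of the children. So the crude approximation of $G_u^{-1/2}$ by $P_u$ causes no loss that accumulates along the tree. The term $I$ in $G_u$ keeps the spectrum away from zero, which is why no condition number appears.}
\end{remark}

\head{4. Normalized slices have short formulas}

Put $m_u=r_u$ for an internal node and $m_u=d$ for a leaf. We measure the tree by the quantities
\begin{equation}\label{Lambda}
\Lambda\ =\ \max_t\ \prod_{u\ni t}2\,m_{u'}m_{u''}\,,\qquad\qquad \Gamma\ =\ \max_t\ \prod_{u\ni t}g_u\,,
\end{equation}
where the products are over the internal nodes containing the site $t$. A leaf has $r_u\le d^4$, so $r_u\kappa_u\le9m_u^6$ for all nodes. Hence $2\le g_u\le(2m_{u'}m_{u''})^7$, and
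$$
d\ \le\ \Lambda\,,\qquad 17\ \le\ \Gamma\ \le\ \Lambda^7\,,\qquad N\ \le\ \Gamma\,.
$$
In this section the registers are the spaces $F_t$.

\begin{prop}\label{p.short}
All contractions in the spaces $\cK_u(E_u)$ and all operators $P_u$ have complexity at most $\Gamma^{11}$.
\end{prop}
{\tt Proof.} For a leaf, the contractions in $\cK_t(E_t)$ are elementary. Let $u$ be internal, write $g=g_u$, and let $s$ bound the complexity of the contractions in $\cK_{u'}(E_{u'})$ and $\cK_{u''}(E_{u''})$. Note that $r_{u'}r_{u''}\le g-1$.

By Lemma~\ref{l.prod}, the contraction $G_u/g$ is a combination of $I$ and of the products $Z_{u',i}Z_{u'',j}$ with coefficients of modulus at most one. So its complexity is at most $3gs$. By Lemma~\ref{l.fun}\,a), the complexity of $P_u$ is at most $24g^3s$.

Let $Z=\cK_u(x)$ be a contraction, $x\in E_u$. By~(\ref{R}) we have $Z=P_uXP_u$, where $X=9(\cK_{u'}\otimes\cK_{u''})(x)$. Then $\|X\|\le\|P_u^{-1}\|^2\le4g$ by~(\ref{P}). The first claim of Lemma~\ref{l.prod} gives
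$$
Z\ =\ \sum_{i,j}c_{ij}\,P_u\,Z_{u',i}\,Z_{u'',j}\,P_u\,,\qquad |c_{ij}|\le4g\,.
$$
This has the form~(\ref{step}) with $w=5g$. Thus $Z$ has complexity at most $120g^4s\le g^{11}s$, and the proposition follows by induction.
\eop

The operators $Y_u$ do not occur in these formulas. So we can afford to approximate them accurately.

\begin{cor}\label{c.Y}
We have $\|Y_u\|\le g_u$. For every $\delta$ there is $\tilde Y_u$ such that $\|\tilde Y_u-Y_u\|\le\delta$ and $\tilde Y_u/g_u$ is a contraction of complexity $\poly(\Gamma,1/\delta)$.
\end{cor}
{\tt Proof.} The first claim follows from~(\ref{P}). Take
$$
\tilde Y_u\ =\ \tfrac13\sum_{j<q}(I-P_u)^j\ =\ Y_u\bigl(I-(I-P_u)^q\bigr)\,,\qquad q=\lceil2\Gamma^2/\delta\rceil\,.
$$
Then $\|\tilde Y_u\|\le g_u$ and $\|\tilde Y_u-Y_u\|\le g_u\exp\bigl(-q/(2\sqrt{g_u})\bigr)\le\delta$. It remains to apply Lemma~\ref{l.fun}\,a).
\eop

\head{5. Circuits for channels}

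For an operator $R:H_u\to F_u$, define $V(R):A_u\to B_u\otimes F_u$ by
$$
V(R)\ket a\ =\ \sum_b\ket b\otimes R\ket{a,b}\,.
$$
This operation respects tensor products, and $V(YR)=(I\otimes Y)V(R)$. Moreover,
\begin{equation}\label{VV}
V(R)^\dagger V(R)\ =\ \tr_{B_u}(R^\dagger R)\,.
\end{equation}
If $R^\dagger R=J$ is the Choi operator of $\Phi$, then $V(R)$ is a Stinespring isometry of $\Phi$ with the environment $F$.

We realize $F_t$ as $A_t\otimes B'_t$, where $B'_t$ is an additional copy of $B_t$. The register of the site $t$ is now $A_t\otimes B_t\otimes B'_t$. Let $\Pi_t$ be the projector onto its subspace where $B_t$ and $B'_t$ are in the state $\ket{0,0}$. We identify $A_t$ with this subspace and extend the operators $V(R)$ by zero to the orthogonal complement. Then $V_t=V(R_t)$ is elementary: it maps $\ket{a,0,0}$ to $d^{-1/2}\sum_b\ket{a,b,b}$.

\begin{theorem}\label{th.tree}
Let $\Phi$ be a channel, and let $\Lambda$ be defined by~(\ref{Lambda}) for its Choi operator and for an arbitrary tree. Then $\Phi$ is implemented with error $\eps$ by a circuit of size $\poly(\Lambda,1/\eps)$.
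\end{theorem}
{\tt Proof.} We apply Sections 3 and 4 with the parallel testers. Put $V_u=V(R_u)$. Then $V_u=Y_uV_{u'}V_{u''}$, and $\|V_u\|\le1$ by~(\ref{VV}) and Proposition~\ref{p.norm}.

Let $\delta=(\eps/72)^2$, and take the operators $\tilde Y_u$ of Corollary~\ref{c.Y} with accuracy $\delta_1=\delta/\Gamma^3$. Define $\tilde V_t=V_t$ and $\tilde V_u=\tilde Y_u\tilde V_{u'}\tilde V_{u''}$, and put $e_u=\|\tilde V_u-V_u\|$. If $e_{u'},e_{u''}\le1$, then
$$
e_u\ \le\ \delta_1+3g_u\max\{e_{u'},e_{u''}\}\,.
$$
Since $4g_u\le g_u^3$, induction gives $e_u\le\delta_1\Gamma_u^3\le\delta$, where $\Gamma_u$ is the value of $\Gamma$ for the subtree rooted at $u$, and $\Gamma_u=1$ for a leaf. In particular, all $\tilde V_u/2$ are contractions. The identity
$$
\tilde V_u/2\ =\ 2g_u\,(\tilde Y_u/g_u)\,(\tilde V_{u'}/2)\,(\tilde V_{u''}/2)
$$
has the form~(\ref{step}) with $w=g_u^2$. Hence the complexity of $\tilde V_u/2$ is at most $\Gamma_u^2$ times a common bound for the operators $\tilde Y_v/g_v$. So it is $\poly(\Gamma,1/\eps)$.

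Let $o$ be the root. We have $r_o=1$ and $\nu_o(J)=1$. Therefore $K=\cK_o(J)$ satisfies $0\le K\le9I$, and $K/9$ has complexity at most $\Gamma^{11}$. Since $(K^{1/2}R_o)^\dagger(K^{1/2}R_o)=J$, the operator
$$
C\ =\ K^{1/2}V_o\ =\ V(K^{1/2}R_o)
$$
is a Stinespring isometry of $\Phi$, extended by zero. Thus $|C|=\Pi_1\cdots\Pi_N$.

By Lemma~\ref{l.fun}\,b), there is a contraction $Q$ of complexity $\poly(\Gamma,1/\eps)$ within $\delta$ of $(K/9)^{1/2}$. The contraction $Z=Q\tilde V_o/2$ has complexity $\poly(\Gamma,1/\eps)$, and $\|C-6Z\|\le6\delta$. Proposition~\ref{p.polar} gives a circuit $U$ of size $\poly(\Lambda,1/\eps)$ with
$$
\bigl\|\,U\iota\,\Pi_1\cdots\Pi_N-\iota\,C\,\bigr\|\ \le\ 36\sqrt\delta\ =\ \eps/2\,.
$$
Two isometries at distance $\eps/2$ define channels at diamond distance at most $\eps$. Discarding $F$ and the ancillas completes the proof.
\eop

\begin{theorem}\label{th.chain}
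Every channel of bond dimension $D$ is implemented with error $\eps$ by a circuit of size $N^{O(\log 2D)}\poly(d,1/\eps)$.
\end{theorem}
{\tt Proof.} Append fewer than $N$ sites carrying identity channels, so that the number of sites becomes a power of two. Take the tree of dyadic intervals. At most two bonds leave an interval, hence $r_u\le D^2$. Only the last internal node of each branch has leaves as children. Therefore
\begin{equation}\label{dyadic}
\Lambda\ \le\ d^2\,(2D^4)^{\log N}\ =\ d^2N^{1+4\log D}\,,
\end{equation}
and Theorem~\ref{th.tree} applies.
\eop

\head{6. Process tensors can be simulated round by round}

Now the sites are rounds of an interaction. In the round $t$, a device receives $A_t$ and returns $B_t$. The user may prepare the next input from everything received so far. We recall the standard description of such devices~\cite{CDP,GW}.

\begin{defi}\label{d.proc}
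An operator $J\ge0$ on $H$ is a process tensor if there are operators $J_t$ on $H_{[1,t]}$ such that $J_0=1$, $J_N=J$, and
\begin{equation}\label{causal}
\tr_{B_t}J_t\ =\ J_{t-1}\otimes I_{A_t}\,,\qquad t=1,\ldots,N\,.
\end{equation}
\end{defi}

Note that $J_t=d^{\,t-N}\tr_{H_{[t+1,N]}}J$ is a slice of $J$.

A {\em user} is a sequence of isometries $\Theta_t:\cM_{t-1}\to A_t\otimes\cM'_t$. The memory $\cM_0$ is one-dimensional, and $\cM_t=\cM'_t\otimes B_t$ includes the output just received. The dimensions of the memories are arbitrary. Define vectors $\theta_t\in H_{[1,t]}\otimes\cM_t$ by
$$
\theta_0=1\,,\qquad \theta_t\ =\ (\Theta_t\theta_{t-1})\otimes\sum_b\ket{b,b}\,,
$$
where one copy of $\ket b$ belongs to $H_t$ and the other to $\cM_t$. After interacting with a device described by $J$, the user holds the state
\begin{equation}\label{final}
\tr_H\bigl[(J\otimes I)\,\ket{\theta_N}\bra{\theta_N}\bigr]\,.
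\end{equation}

A {\em sequential circuit} is a sequence of circuits $U_1,\ldots,U_N$. The circuit $U_t$ acts on $A_t$, on the qubits kept from earlier rounds, and on fresh qubits, among which is $B_t$. The register $B_t$ is then given to the user and is not touched again. A sequential circuit {\em simulates $J$ with error $\eps$} if every user ends with a state within $\eps$ of~(\ref{final}) in the trace norm.

Theorem~\ref{th.chain} does not provide such a simulation, because its circuit needs all inputs at once. We use the same normalization with other testers. The only {\em sequential tester} on the empty interval is the number $1$. A sequential tester on an interval $[k,l]$ is an operator $S\otimes I_{B_l}$, where $S\ge0$ and $\tr_{A_l}S$ is a sequential tester on $[k,l-1]$.

\begin{lemma}\label{l.seq}
Sequential testers satisfy {\rm (T1)} on all intervals, and satisfy {\rm (T2)} and {\rm (T3)} for any two adjacent intervals. If $J$ is a process tensor, then $\tr(TJ_t)=1$ for every sequential tester $T$ on $[1,t]$. For every user, $\tr_{\cM_t}\ket{\theta_t}\bra{\theta_t}$ is a sequential tester on $[1,t]$.
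\end{lemma}
The proof is in the Appendix.

\begin{theorem}\label{th.proc}
Every process tensor that is a matrix product operator of bond dimension $D$ is simulated with error $\eps$ by a sequential circuit of total size $N^{O(\log 2D)}\poly(d,1/\eps)$. After the round $t$, the circuit keeps only $2t\log d$ qubits.
\end{theorem}
{\tt Proof.} Append rounds that discard the input and return $\ket0$, so that $N$ becomes a power of two. Apply Sections 3 and 4 to the tree of dyadic intervals with the sequential testers. By~(\ref{dyadic}), it suffices to obtain the size $\poly(d,\Gamma,1/\eps)$.

\smallskip

{\em Coordinates on a prefix.} Let $\cP(t)$ be the partition of $[1,t]$ into maximal dyadic intervals. Put
$$
R_{[t]}\ =\ \bigotimes_{u\in\cP(t)}R_u\,,\qquad K_t\ =\ \Bigl(\bigotimes_{u\in\cP(t)}\cK_u\Bigr)(J_t)\,,
$$
so that $J_t=R_{[t]}^\dagger K_tR_{[t]}$. For $t=0$, both operators equal $1$. If $t<N$, the members of $\cP(t)$ are children of distinct nodes containing $t+1$. Hence $\prod_{u\in\cP(t)}r_u\kappa_u\le\Gamma$. For $t=N$ this product is $9\le\Gamma$.

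By~(\ref{nest}) and Lemma~\ref{l.seq}, the second part of Lemma~\ref{l.prod} applies to $J_t$. It shows that $0\le K_t\le\Gamma I$. It also writes $K_t/\Gamma$ as a sum of at most $\Gamma$ products of basis operators, with coefficients of modulus at most one and with at most $\log N+1$ factors in each product. By Proposition~\ref{p.short}, the complexity of $K_t/\Gamma$ is $\poly(\Gamma)$.

\smallskip

{\em One round.} Let $u_1\subset\cdots\subset u_k$, $k\ge0$, be the internal nodes whose last site is $t$. The partition $\cP(t)$ is obtained from $\cP(t-1)$ and $\{t\}$ by the merges at these nodes. So~(\ref{R}) gives $R_{[t]}=Y_{u_k}\cdots Y_{u_1}(R_{[t-1]}\otimes R_t)$. Define
$$
C_t\ =\ K_t^{1/2}\,Y_{u_k}\cdots Y_{u_1}\,V_t\,.
$$
This operator acts on the registers $F_1,\ldots,F_{t-1}$ and $A_t\otimes B_t\otimes B'_t$. It does not involve the outputs already released. For $h\in H_{[1,t-1]}$ we have
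\begin{equation}\label{Ct}
C_t\bigl(R_{[t-1]}h\otimes\ket{a,0,0}\bigr)\ =\ \sum_b\ket b\otimes K_t^{1/2}R_{[t]}\bigl(h\otimes\ket{a,b}\bigr)\,.
\end{equation}
The inner products of the right-hand sides are the matrix elements of $\tr_{B_t}J_t$. By~(\ref{causal}), this operator equals $R_{[t-1]}^\dagger K_{t-1}R_{[t-1]}\otimes I_{A_t}$. Since $R_{[t-1]}$ is invertible and $C_t=C_t\Pi_t$, we conclude that
\begin{equation}\label{absC}
|C_t|\ =\ K_{t-1}^{1/2}\otimes\Pi_t\,.
\end{equation}

Put $M=\Gamma^{1/2}g_{u_1}\cdots g_{u_k}\le\Gamma^{3/2}$. Then $C_t/M$ is the product of the contractions $(K_t/\Gamma)^{1/2}$, $Y_{u_j}/g_{u_j}$ and $V_t$. Replace all factors but $V_t$ by the approximations of Lemma~\ref{l.fun}\,b) and Corollary~\ref{c.Y} with accuracy $\delta$. We get a contraction $Z$ of complexity $\poly(\Gamma,1/\delta)$, on the same registers, with $\|C_t-MZ\|\le M(k+1)\delta\le\Gamma^3\delta$. Take $\delta=\Gamma^{-5}(\eps/12N)^2$. Proposition~\ref{p.polar} gives a circuit $U_t$ of size $\poly(d,\Gamma,1/\eps)$ such that
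\begin{equation}\label{Ut}
\bigl\|\,U_t\iota\,|C_t|-\iota\,C_t\,\bigr\|\ \le\ \frac{\eps}{2N}\,.
\end{equation}
The circuits $U_1,\ldots,U_N$ form a sequential circuit. The ancillas of $U_t$ are never used again, so only $F_{[1,t]}$ has to be kept after the round $t$.

\smallskip

{\em The error.} Fix a user and put
$$
\Psi_t\ =\ \bigl(K_t^{1/2}R_{[t]}\otimes I\bigr)\theta_t\,,\qquad
\Xi_t\ =\ \bigl((R_{[t-1]}\otimes I)\,\Theta_t\theta_{t-1}\bigr)\otimes\ket{0,0}_{B_tB'_t}\,.
$$
By Lemma~\ref{l.seq}, the vector $\Psi_t\in F_{[1,t]}\otimes\cM_t$ has norm one. The reduced state of $\Psi_N$ on $\cM_N$ is~(\ref{final}). For the tester $T=\tr_{\cM_{t-1}}\ket{\theta_{t-1}}\bra{\theta_{t-1}}$, property (T3) and Proposition~\ref{p.norm} give
$$
\|\Xi_t\|^2\ =\ \tr\bigl(T\,R_{[t-1]}^\dagger R_{[t-1]}\bigr)\ \le\ \prod_{u\in\cP(t-1)}\nu_u(R_u^\dagger R_u)\ \le\ 1\,.
$$
Formulas~(\ref{absC}) and~(\ref{Ct}) say that
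$$
|C_t|\,\Xi_t\ =\ (\Theta_t\Psi_{t-1})\otimes\ket{0,0}\,,\qquad C_t\,\Xi_t\ =\ \Psi_t\,.
$$
By~(\ref{Ut}), the move of the user followed by $U_t$ takes $\Psi_{t-1}$ to a vector within $\eps/(2N)$ of $\iota\Psi_t$. All these maps are isometries, so the errors add. The final joint vector is within $\eps/2$ of $\Psi_N$ with all ancillas in the state $\ket0$. Hence the state of the user is within $\eps$ of~(\ref{final}) in the trace norm.
\eop

\begin{remark}
{\em The operator $K_{t-1}$ may be singular or badly conditioned, and it is never inverted. The estimate~(\ref{Ut}) is needed only on the vector $\Xi_t$, whose norm is at most one for every adaptive user. This is the purpose of normalizing with the sequential testers.}
\end{remark}

\head{7. Applications and open problems}

\subhead{7.1. Other tensor networks}

An operator on $H$ is a {\em tensor network of bond dimension $D$} on a graph whose vertices are the sites if it has the form of Definition~\ref{d.mpo}, with one summation index in $\{1,\ldots,D\}$ for each edge. If $e$ edges leave a set $u$, then $r_u\le D^e$.

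\begin{cor}\label{c.net}
Let the Choi operator of $\Phi$ be a tensor network of bond dimension $D$.

{\rm a)} If the graph is a tree of maximal degree at most three, then $\Phi$ is implemented with error $\eps$ by $N^{O(\log dD)}\poly(1/\eps)$ gates.

{\rm b)} If the graph is a square grid whose side $\sqrt N$ is a power of two, then $D^{O(\sqrt N)}\poly(d,N,1/\eps)$ gates suffice.
\end{cor}
{\tt Proof.} a) We split connected pieces by deleting one edge at a time. Consider a piece with $n\ge2$ vertices. If at most three edges leave it, choose an edge that gives two parts with at most $(2n+1)/3\le5n/6$ vertices each. If four edges leave it, choose an edge that separates them into two pairs. Both choices are possible because the degrees are at most three. In the second case, three edges leave each part. The resulting binary tree has depth $O(\log N)$, and $r_u\le D^4$ for all its nodes. Thus $\Lambda\le(dD)^{O(\log N)}$.

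b) Bisect each rectangle across its longer side. The perimeters are halved every two steps, so their sum along a branch is $O(\sqrt N)$. Thus $\Lambda\le d^2ND^{O(\sqrt N)}$.

In both cases Theorem~\ref{th.tree} applies.
\eop

\subhead{7.2. Measurements}

A measurement with effects $M_b$, indexed by strings $b$, is the channel with the Choi operator $\sum_bM_b\otimes\ket b\bra b$. So Theorem~\ref{th.chain} covers every measurement whose effects have a joint matrix product form. In particular, we obtain the following.

\begin{cor}
Let $M$ be a matrix product operator of bond dimension $D$ on $A$ with $0\le M\le I$. Then the measurement $\{M,\,I-M\}$ is implemented with error $\eps$ by a circuit of size~(\ref{size}).
\end{cor}
{\tt Proof.} Write the outcome into the first output site and set the other outputs to zero. The Choi operator is the sum of a product operator and of the tensor product of $M$ with single-site operators. Its bond dimension is at most $D+1$.
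\eop

\subhead{7.3. Open problems}

The exponent in~(\ref{size}) grows with $D$, because the formula for a node contains $\poly(D)$ copies of the formulas for its children. For $D$ polynomial in $N$, our bound is quasi-polynomial.

\medskip

\noindent\textbf{Problem 1.} {\em Does every channel of bond dimension $D$ have a circuit of size $\poly(N,D,d,1/\eps)$?}

\medskip

Our circuits depend on the elements $\sigma_u$ and on the Auerbach bases. These are defined through positivity and norms of matrix product operators, and testing such positivity is NP-hard in general~\cite{KGE}.

\medskip

\noindent\textbf{Problem 2.} {\em For fixed $D$, can the circuits of Theorems~\ref{th.chain} and~\ref{th.proc} be constructed in polynomial time, under the promise that the given tensors define a channel or a process tensor?}

\head{8. Appendix}

{\tt Proof of Proposition~\ref{p.enc}.} We first construct a connected acyclic directed graph with a source $x_0$, a sink $x_1$, and at most $s$ edges. Each edge is labelled by an operator $cE$, where $E$ is elementary and $|c|\le s$. Let $P(x,y)$ be the sum, over all paths from $x$ to $y$, of the products of the labels, with later edges on the left; $P(x,x)=I$. The graph will satisfy
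\begin{equation}\label{paths}
P(x_0,x_1)=Z\,,\qquad \|P(x_0,y)\|\le s\,,\qquad \|P(x,x_1)\|\le s\,,\qquad \|P(x,y)\|\le s^2
\end{equation}
for all vertices $x,y$.

For an elementary operator, take a single edge. Let $Z$ be given by~(\ref{step}), and suppose that the graphs for the $Z_{ik}$ have been constructed with the parameter $s$. For each $i$, form a chain that consists of an edge labelled $c_iI$ followed by copies of the graphs of $Z_{ib_i},\ldots,Z_{i1}$, joined in series. Identify the initial vertices of all chains, and also their final vertices. The new graph has at most $ws$ edges, and $P(x_0,x_1)=Z$ is a contraction.

Any other nonzero path sum with $x\ne y$ is taken within one chain. If $x$ and $y$ lie in the same copy, we use the induction hypothesis. Otherwise, the sum factors at the junctions of the chain. Each copy that is traversed completely contributes a contraction $Z_{ik}$. The at most two copies traversed partially contribute factors of norm at most $s$. The first edge, if it is used, contributes at most $w$. Hence $\|P(x_0,y)\|\le ws$, $\|P(x,x_1)\|\le s$, and $\|P(x,y)\|\le(ws)^2$. This proves~(\ref{paths}) with the parameter $ws$.

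Now introduce a register whose basis states are the vertices, adding isolated vertices to make its dimension a power of two. Put
$$
L\ =\ I-\sum_{e:\,x\to y}\ket y\bra x\otimes c_eE_e\,.
$$
The graph is acyclic, so $L^{-1}=\sum_{x,y}\ket y\bra x\otimes P(x,y)$. There are at most $s+1$ vertices that are not isolated, and~(\ref{paths}) gives $\|L^{-1}\|\le\beta=(s+1)s^2$. With $\gamma=1+\sum|c_e|\le1+s^2$, the operator $L^\dagger/\gamma$ is encoded by a circuit of size $\poly(d,s)$. Apply Theorem~A to it with the polynomial
$$
p(x)\ =\ \frac xn\sum_{j<n}(1-x^2)^j\ =\ \frac{1-(1-x^2)^n}{nx}\,,\qquad n=\lceil\beta^3\gamma^2/\delta\rceil\,,
$$
which is odd and bounded by one on $[-1,1]$. The singular values of $L/\gamma$ are at least $1/(\beta\gamma)$. So the encoded operator, multiplied by $\alpha=n/\gamma$, differs from $L^{-1}$ by at most $\beta\exp(-n/(\beta\gamma)^2)\le\delta$. Finally, we regard the vertex register as an ancilla and select the block $\bra{x_1}\cdot\ket{x_0}$ by NOT gates. The corresponding block of $L^{-1}$ is $Z$.
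\eop

{\tt Proof of Proposition~\ref{p.polar}.} Apply Proposition~\ref{p.enc} with accuracy $\delta/M$, and put $\tilde C=M\tilde Z$. Then $\|\tilde C-C\|\le2\delta$, and both $C$ and $\tilde C$ have norm at most $2M$. The circuit obtained encodes $\tilde C/\alpha$ exactly, for some $\alpha=\poly(s,M,1/\delta)$.

Write $\tilde C=O|\tilde C|$ with a unitary $O$. By~(\ref{fq}), the odd polynomial $p(x)=xf_n(x^2)$ satisfies $0\le p(x)\le1$ and $x^2(1-p(x))\le1/n$ on $[0,1]$. Take $n=\lceil2\alpha^2/\delta^2\rceil$. Theorem~A gives a circuit $U$ of the required size that encodes $O\,p(|\tilde C|/\alpha)$. For a unit vector $\psi$,
$$
\bigl\|U\iota|\tilde C|\psi-\iota\tilde C\psi\bigr\|^2\ =\ 2\,\bra\psi\,|\tilde C|^2\bigl(I-p(|\tilde C|/\alpha)\bigr)\ket\psi\ \le\ \frac{2\alpha^2}{n}\ \le\ \delta^2\,.
$$
For positive semidefinite operators one has $\|X^{1/2}-Y^{1/2}\|\le\|X-Y\|^{1/2}$~\cite[Theorem X.1.1]{Bh}. Therefore
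$$
\bigl\||C|-|\tilde C|\bigr\|\ \le\ \|C^\dagger C-\tilde C^\dagger\tilde C\|^{1/2}\ \le\ \sqrt{8M\delta}\,.
$$
By the triangle inequality, $\|U\iota|C|-\iota C\|\le\sqrt{8M\delta}+3\delta\le6\sqrt{M\delta}$. Neither this construction nor that of Proposition~\ref{p.enc} touches other registers.
\eop

{\tt Proof of Lemma~\ref{l.seq}.} Property (T1) follows by induction on the length of the interval. The set of testers is closed, and by (T1) it is bounded.

Let $u'$ immediately precede $u''$, and let $l$ be the last site of $u''$. We use induction on $|u''|$. For (T2), write $T''=S\otimes I_{B_l}$. Then $T'\otimes S\ge0$, and $\tr_{A_l}(T'\otimes S)=T'\otimes\tr_{A_l}S$ is a tester by the induction hypothesis.

For (T3), fix $x'\ge0$ and write $T[x']=\tr_{u'}[T(x'\otimes I)]$. We claim that for every tester $T$ on $u'\cup u''$, the operator $T[x']$ equals $\lambda T''$, where $T''$ is a tester on $u''$ and $0\le\lambda\le\nu_{u'}(x')$. This is clear for empty $u''$. Otherwise $T=S\otimes I_{B_l}$ and $T[x']=S[x']\otimes I_{B_l}$, where $S[x']\ge0$. By the induction hypothesis, $\tr_{A_l}S[x']=(\tr_{A_l}S)[x']$ is $\lambda$ times a tester. If $\lambda>0$, then $T[x']/\lambda$ is a tester; if $\lambda=0$, then $S[x']=0$. This proves the claim, and hence $\tr[T(x'\otimes x'')]\le\nu_{u'}(x')\nu_{u''}(x'')$.

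For a tester $T=S\otimes I_{B_t}$ on $[1,t]$, equality~(\ref{causal}) gives $\tr(TJ_t)=\tr[(\tr_{A_t}S)J_{t-1}]$. By induction this equals one.

Finally, $\tr_{\cM_t}\ket{\theta_t}\bra{\theta_t}=S\otimes I_{B_t}$ with $S=\tr_{\cM'_t}\ket{\Theta_t\theta_{t-1}}\bra{\Theta_t\theta_{t-1}}\ge0$. Since $\Theta_t$ is an isometry, $\tr_{A_t}S=\tr_{\cM_{t-1}}\ket{\theta_{t-1}}\bra{\theta_{t-1}}$. The last assertion follows by induction.
\eop

\end{document}
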